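\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}

\begin{document}

\title[Carleson's $\ve^2$ conjecture for multiple junctions]{Carleson's $\ve^2$ conjecture for multiple junctions and the three-phase Friedland-Hayman inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
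Consider $k$ arbitrary disjoint Borel subsets of $\R^d$, with $d\ge3$ and $2\le k\le d$. Let $\ve(x,r)$ measure how far they are from cutting the sphere $\partial B(x,r)$ into the regular simplicial partition. We prove that the set where $\int_0^1\ve(x,r)^2\,dr/r<\infty$ is $(d-k+1)$-rectifiable. The case $k=2$ is the higher dimensional Carleson $\ve^2$ theorem of Fleschler, Tolsa and Villa. All cases follow from one pointwise inequality: for each $x$ and $r$ there is a plane $L$ of dimension $d-k+1$ such that
$$\dist(y,L)\le Cr\,\big(\bar\ve(x,r)+\bar\ve(y,r)\big)$$
for every $y$ near $x$, where $\bar\ve$ is an average of $\ve$ over the radii up to $r$.

We also prove, in every dimension $d\geq3$, the three-phase Friedland-Hayman inequality for all triples close in measure to the $Y$-partition, with a sharp quadratic remainder. This gives a purely spectral criterion for the rectifiability of triple junctions, and a rectifiability theorem for the three-phase Alt-Caffarelli-Friedman functional.
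\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the points where several disjoint sets meet, and what can be said about them by looking only at the spheres centered there. For two sets this is the subject of Carleson's $\ve^2$ conjecture. We prove the corresponding theorem for junctions of any number $k\le d$ of sets in $\R^d$, $d\geq3$. It follows from an inequality that holds at every pair of points and appears to be new already for $k=2$. For triple junctions we also obtain a spectral version, parallel to the two-phase theory of \cite{FTV1,FTV2}.

\subsection{Carleson's conjecture and multiple junctions}

Carleson conjectured that the tangent points of a Jordan curve are characterized, up to zero length, by the square Dini condition on a coefficient that compares the arcs cut out on small circles with half circles. This was proved by Jaye, Tolsa and Villa \cite{JTV}. Fleschler, Tolsa and Villa formulated a version in higher dimensions in \cite{FTV1} and proved it in \cite{FTV2}. Their rectifiability theorem is the following.

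\begin{theorem}[\cite{FTV2}]\label{teoFTV}
Let $A_1,A_2\subset\R^d$ be disjoint Borel sets. Let $\ve(x,r)$ be the least proportion of $\partial B(x,r)$ on which $A_1,A_2$ fail to contain two complementary hemispheres. Then the set of points $x$ with $\int_0^1\ve(x,r)^2\,dr/r<\infty$ is $(d-1)$-rectifiable.
\end{theorem}

A quantitative version for Ahlfors regular domains is in \cite{CaTV}, and versions for $C^{1,\alpha}$ domains are in \cite{CET,TW}. All these results concern interfaces of codimension one. A partition into more than two sets also has strata of higher codimension, and the model for the points where $k$ sets meet is the following cone.

Let $2\le k\le d$. Denote by $\PP$ the family of regular simplices $P=(v_1,\dots,v_k)$ in $\R^d$ with $\sum_iv_i=0$ and $|v_i-v_j|=1$ for $i\ne j$. Each $P$ splits $\R^d$, up to a null set, into the cones
$$C_i(P)=\{z:\ v_i\cdot z>v_j\cdot z\ \text{ for all } j\ne i\}.$$
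We write $P(z)=i$ when $z\in C_i(P)$. The cones are invariant under translations by the orthogonal complement of the $v_i$, which we call the \emph{spine}. Its dimension is
$$m=d-k+1.$$
For $k=2$ we get two half-spaces. For $k=3$ we get the $Y$-partition, three wedges of angle $2\pi/3$.

Let $\sigma$ be the normalized surface measure on $\bS=\bS^{d-1}$. Given disjoint Borel sets $A_1,\dots,A_k\subset\R^d$, define
$$\ve(x,r)=\min_{P\in\PP}\ \sigma\big(\{\theta\in\bS:\ x+r\theta\notin A_{P(\theta)}\}\big),\qquad
\bar\ve(x,r)=\frac1{r^d}\int_0^r\ve(x,\rho)\,\rho^{d-1}\,d\rho .$$
For $k=2$ this is the coefficient of Theorem \ref{teoFTV}. The minimizing $P$ may change arbitrarily from one radius to another. So $\ve$ gives no direct information about the sets inside a ball, and this is the basic difficulty in Carleson's problem. Our first result shows that, nevertheless, the coefficients control flatness point by point.

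\begin{theorema}\label{teoA}
Let $d\ge3$ and $2\le k\le d$. There are $c,C>0$, depending only on $d$, with the following property. Let $A_1,\dots,A_k\subset\R^d$ be disjoint Borel sets. For every $x\in\R^d$ and $r>0$ there is an $m$-plane $L$ through $x$ such that
\begin{equation}\label{eqA}
\dist(y,L)\le C\,r\,\big(\bar\ve(x,r)+\bar\ve(y,r)\big)\qquad\text{for all } y\in B(x,cr).
\end{equation}
\end{theorema}

No smallness, density or regularity is assumed, and the plane does not depend on $y$. For a Radon measure $\mu$, put
$$\beta_\mu(x,r)^2=\inf_L\frac1{r^m}\int_{B(x,r)}\Big(\frac{\dist(y,L)}r\Big)^2d\mu(y),$$
where the infimum is over all $m$-planes.

\begin{theorema}\label{teoB}
Under the assumptions of Theorem \ref{teoA}, the following holds.
\begin{itemize}
\item[(a)] If $\mu(B(x,r))\le C_\mu r^m$ for all $x$ and $r$, then for every ball $B$ of radius $R$,
$$\int_B\int_0^R\beta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\le C\,C_\mu\int_{2B}\int_0^{CR}\ve(x,r)^2\,\frac{dr}r\,d\mu(x).$$
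\item[(b)] The set $\big\{x\in\R^d:\int_0^1\ve(x,r)^2\,\frac{dr}r<\infty\big\}$ is $(d-k+1)$-rectifiable.
\end{itemize}
\end{theorema}

For $k=2$, part (b) is Theorem \ref{teoFTV} in dimensions $d\ge3$, which we do not use. By (a) and \cite{DS}, an Ahlfors $m$-regular measure $\mu$ is uniformly rectifiable whenever $\ve(x,r)^2\,d\mu(x)\,dr/r$ is a Carleson measure.

The idea of the proof is to play the spheres centered at $x$ against those centered at $y$. The two families intersect along parallels, and a simplicial partition can be recovered from its traces on suitable parallels. Hence the best $P$ cannot turn much while the radius moves by $|x-y|$. Once this is known, comparing the volumes of $A_i$ in $B(x,\rho)$ and $B(y,\rho)$ shows that $y-x$ is almost contained in the spine. In the plane a parallel is just a pair of points, and the argument does not apply.

\subsection{The three-phase Friedland-Hayman inequality}

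The characteristic constant of an open set $\Omega\subset\bS$ is the number $\alpha\ge0$ such that $\alpha(\alpha+d-2)$ is the first Dirichlet eigenvalue of $\Omega$. We set $\alpha=\infty$ if $\Omega$ is empty. For two disjoint sets, Friedland and Hayman \cite{FH} proved that $\alpha_1+\alpha_2\ge2$. Sharp quantitative forms are due to Allen, Kriventsov and Neumayer \cite{AKN1} and to \cite{FTV1}. They rest on stability for the Faber-Krahn inequality.

For three sets, the lunes $L_i(P)=C_i(P)\cap\bS$ have characteristic constant $3/2$. The inequality $\alpha_1+\alpha_2+\alpha_3\ge9/2$ goes back to a conjecture of Bishop \cite{Bi}. The weaker inequality $\max_i\alpha_i\ge3/2$ was proved by Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT} on $\bS^2$. For higher dimensions see Soave and Terracini \cite{ST} and Ognibene and Velichkov \cite{OV1}. The extremal sets are not caps, so Faber-Krahn inequalities cannot give sharp results here.

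For disjoint open sets $\Omega_1,\Omega_2,\Omega_3\subset\bS$, let
$$\ve(\Omega)=\min_{P\in\PP}\sum_i\sigma\big(L_i(P)\setminus\Omega_i\big).$$
Let $u_i$ and $U_i^P$ be non-negative first eigenfunctions of $\Omega_i$ and $L_i(P)$, extended by zero and normalized in $L^2(\bS)$.

\begin{theorema}\label{teoC}
Let $d\ge3$. There are $\ve_0,c>0$, depending only on $d$, such that the following holds for all disjoint open sets $\Omega_1,\Omega_2,\Omega_3\subset\bS$.
\begin{itemize}
\item[(a)] If $\ve(\Omega)\le\ve_0$, then
\begin{equation}\label{eqC}
\alpha_1+\alpha_2+\alpha_3-\frac92\ \ge\ c\,\min_{P\in\PP}\sum_i\Big(\sigma\big(\Omega_i\triangle L_i(P)\big)^2+\|u_i-U^P_i\|_{L^2(\bS)}^2\Big).
\end{equation}
In particular, the left hand side is at least $c\,\ve(\Omega)^2/3$.
\item[(b)] Without any smallness assumption, $\max_i\alpha_i-\frac32\ge c\,\ve(\Omega)^2$.
\end{itemize}
\end{theorema}

The exponent in (a) is sharp. Indeed, a lune of angle $\vartheta$ has $\alpha=\pi/\vartheta$. So for three lunes of angles $\frac{2\pi}3+t$, $\frac{2\pi}3-t$, $\frac{2\pi}3$, the deficit is comparable to $t^2$ while $\ve(\Omega)\approx|t|$. We stress that (a) covers only triples that are close in measure to the $Y$-partition. We do not prove Bishop's conjecture for arbitrary triples.

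The proof linearizes at the $Y$-partition, with no selection principle. It borrows the signed functions $u_i-\sum_{j\ne i}u_j$ from \cite{CoTV} and the use of antiperiodic functions from \cite{HHT}. A related linearization underlies the epiperimetric inequality of \cite{OV1}.

\subsection{A spectral criterion and the Alt-Caffarelli-Friedman functional}

Now let $\Omega_1,\Omega_2,\Omega_3\subset\R^d$ be disjoint open sets. Let $\alpha_i(x,r)$ be the characteristic constant of $\{\theta\in\bS:x+r\theta\in\Omega_i\}$, and put
$$\delta(x,r)=\min\Big(1,\ \Big|\sum_i\alpha_i(x,r)-\frac92\Big|+\sum_i\Big|\alpha_i(x,r)-\frac32\Big|^2\Big).$$
The first term is the three-phase analogue of the Friedland-Hayman deficit used in \cite{FTV1,FTV2}. The second is the analogue of the coefficient proposed in \cite{AKN2}.

\begin{theorema}\label{teoD}
Let $d\ge3$ and let $\Omega_1,\Omega_2,\Omega_3\subset\R^d$ be disjoint open sets. Then the set of points $x$ with $\int_0^1\delta(x,r)\,\frac{dr}r<\infty$ is $(d-2)$-rectifiable. The same is true of the set of points $x$ such that
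$$\lim_{r\to0}\ve(x,r)=0\qquad\text{and}\qquad\int_0^1\min\Big(1,\sum_i\alpha_i(x,r)-\frac92\Big)\frac{dr}r<\infty.$$
\end{theorema}

Allen, Kriventsov and Neumayer \cite{AKN2} proved that the set where the Alt-Caffarelli-Friedman functional has a positive limit is rectifiable. We obtain a counterpart in codimension two.

\begin{coro}\label{coroACF}
Let $u_1,u_2,u_3$ be continuous non-negative subharmonic functions in an open subset of $\R^d$, $d\ge3$, with disjoint positivity sets $\Omega_i$. Set
$$J(x,r)=\prod_{i=1}^3\frac1{r^3}\int_{B(x,r)}\frac{|\nabla u_i(y)|^2}{|y-x|^{d-2}}\,dy.$$
At every point $x$ of this open set where $\ve(x,r)\to0$ as $r\to0$, the function $J(x,\cdot)$ is non-decreasing for small $r$. The set of such points with $J(x,0^+)>0$ is $(d-2)$-rectifiable.
\end{coro}

\subsection{Two examples}
For two sets, Carleson's condition is closely tied to the existence of tangents. For three sets the situation is different. In Section \ref{secex} we show that the square Dini condition on $\ve$ neither implies nor follows from the existence of a tangent $Y$-cone, even almost everywhere on the junction. So Theorem \ref{teoB}(b) cannot be turned into a characterization of such tangent points.

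\section{Preliminaries}

\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $d$, unless stated otherwise, and $a\approx b$ if $a\lesssim b\lesssim a$. Lebesgue measure is denoted by $|\cdot|$. Integrals and $L^2$ norms on $\bS$ are taken with respect to $\HH^{d-1}$. A set is $m$-rectifiable if it is covered, up to an $\HH^m$-null set, by countably many Lipschitz images of $\R^m$.

\subsection{Simplicial partitions}
The family $\PP$ is an orbit of $O(d)$, and so a compact manifold. We put
$$w_{ij}(P)=v_i-v_j,\qquad |P-Q|=\max_i|v_i(P)-v_i(Q)|.$$
The \emph{wall} $ij$ of $P$ is the relative interior of the common facet of $C_i(P)$ and $C_j(P)$. Its unit normal is $w_{ij}(P)$. If $P(\theta)=i$ and $Q(\theta)=j\neq i$, then $w_{ij}(P)\cdot\theta$ and $w_{ij}(Q)\cdot\theta$ have opposite signs. Therefore
\begin{equation}\label{eqPQ}
\sigma(\{P\ne Q\})\lesssim|P-Q|.
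\end{equation}
Conversely, the cones determine the $w_{ij}$, so $\sigma(\{P\ne Q\})=0$ only if $P=Q$. By compactness, $|P-Q|$ is small whenever $\sigma(\{P\ne Q\})$ is small. By symmetry,
\begin{equation}\label{eqmom}
\sigma(C_i(P)\cap\bS)=\frac1k,\qquad\int_{C_i(P)\cap\bS}\theta\,d\HH^{d-1}(\theta)=c_{d,k}\,v_i,\quad c_{d,k}>0.
\end{equation}
The quantity minimized in the definition of $\ve(x,r)$ is Borel in $(x,r)$ and continuous in $P$. Hence $\ve$ is a Borel function and minimizers can be selected in a Borel way.

\subsection{Two rectifiability criteria}

\begin{theorem}[Azzam and Tolsa \cite{AT}]\label{teoAT}
Let $\mu$ be a finite Borel measure in $\R^d$. Suppose that at $\mu$-a.e.\ $x$ the upper $m$-dimensional density of $\mu$ is positive and finite, and $\int_0^1\beta_\mu(x,r)^2\,dr/r<\infty$. Then $\mu$ is concentrated on an $m$-rectifiable set.
\end{theorem}

\begin{theorem}[De Lellis and Fleschler \cite{DF}]\label{teoDF}
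Let $1\le m<d$ and let $E\subset\R^d$ be Borel. If every closed subset of $E$ with finite $\HH^m$ measure is $m$-rectifiable, then $E$ is $m$-rectifiable.
\end{theorem}

\subsection{Harmonic maps into a tripod}\label{sectri}
The following facts are needed only for Theorem \ref{teoC}(b) and the first part of Theorem \ref{teoD}. Let $B$ be the unit ball. Consider triples $h=(h_1,h_2,h_3)$ of non-negative functions in $H^1(B)$ with $h_ih_j=0$ for $i\ne j$. We call $h$ a \emph{minimizer} if it minimizes $\int_B|\nabla h|^2$ among such triples with the same trace. See \cite{GS,CoTV,CL} for (H1), (H2) and the last assertion of (H3), \cite{ST,OV1} for the rest, and the survey \cite{OV2}.

\begin{itemize}
\item[(H1)] Each admissible trace has a unique minimizer, which is continuous in $B$. If the traces converge in $L^2(\bS)$, the minimizers converge locally uniformly. If the trace of $h_i$ vanishes, then $h_i\equiv0$.
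\item[(H2)] If $h\not\equiv0$, then $h$ does not vanish identically near $0$, and the frequency $N_h(r)=r\int_{B(0,r)}|\nabla h|^2\big/\int_{\partial B(0,r)}|h|^2$ is non-decreasing on $(0,1]$. If it is constant, then $h$ is homogeneous of that degree.
\item[(H3)] If $h(0)=0$, then $N_h(0^+)=1$ or $N_h(0^+)\ge3/2$. In the first case exactly two components of $h$ are non-trivial near $0$. Moreover, the remaining component vanishes in a fixed neighborhood of $0$ for all minimizers that are close enough to $h$, locally uniformly.
\item[(H4)] The trace of a non-zero $\frac32$-homogeneous minimizer is a positive multiple of $(U_1^P,U_2^P,U_3^P)$ for some $P\in\PP$.
\end{itemize}

\section{Proof of Theorem \ref{teoA}}

\subsection{Traces on parallels}

Fix a unit vector $e$. By rotation invariance, no constant below depends on $e$. For $|t|<1$ and a unit vector $\omega\perp e$, put
$$\theta(t,\omega)=te+\sqrt{1-t^2}\,\omega.$$
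We call $\{\theta(t,\omega)\}_\omega$ the \emph{parallel} of height $t$. Let $\nu$ be the normalized surface measure in the variable $\omega$. For $P,Q\in\PP$ and $a\ge0$, define
$$D_t(P,Q,a)=\nu\big(\{\omega:\ P(\theta(t,\omega))\ne Q(\theta(t,\omega)-ae)\}\big),\qquad
\tau(P)=\max_{i,j}|w_{ij}(P)\cdot e|.$$
If $\Pi_P$ is the orthogonal projection onto the span of the $v_i$, then $\tau(P)\approx|\Pi_Pe|$. So $\tau(P)$ measures the distance from $e$ to the spine.

If $t\ne a$, none of the affine functions $\omega\mapsto w_{ij}(Q)\cdot(\theta(t,\omega)-ae)$ vanishes identically, and so each vanishes only on a $\nu$-null set. Consequently,
\begin{equation}\label{eqcont}
(Q,t,a)\mapsto Q(\theta(t,\cdot)-ae)\ \text{ is continuous in $\nu$-measure on }\{t\ne a\}.
\end{equation}

The next lemma says that a partition can be read off from suitable parallels. Notice that $Q$ is arbitrary.

\begin{lemma}\label{lemtrace}
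Let $P_0\in\PP$. If $k=2$, assume that $\tau(P_0)<1$. Then there are a neighborhood $\UU$ of $P_0$, constants $a_0,C>0$, a connected graph with vertices $1,\dots,k$, and for each edge $ij$ an open interval $T_{ij}\Subset(-1,1)$, such that
\begin{equation}\label{eqtrace}
|w_{ij}(P)-w_{ij}(Q)|\le C\big(D_t(P,Q,a)+a\,\tau(P)\big)
\end{equation}
for all $P\in\UU$, $Q\in\PP$, $t\in T_{ij}$ and $0\le a\le a_0$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $P_0$, and we write $D=D_t(P,Q,a)$.

\smallskip\noindent\emph{Step 1: one crossing.}
Let $q=\theta(t_0,\omega_0)$ belong to the wall $ij$ of $P_0$. We call $q$ a \emph{crossing} if $\omega\mapsto w_{ij}(P_0)\cdot\theta(t_0,\omega)$ has non-zero gradient at $\omega_0$. Equivalently, the projection of $e$ onto the hyperplane $H=w_{ij}(P_0)^\perp$ is not a multiple of $q$.

Let $q$ be a crossing. For $(P,t)$ near $(P_0,t_0)$, we can choose coordinates $(\xi,\eta)\in(-b,b)\times(-b,b)^{d-3}$ near $\omega_0$, depending smoothly on $(P,t)$, with $\xi=w_{ij}(P)\cdot\theta(t,\omega)$. If $b$ is small, then $P=i$ for $\xi>0$ and $P=j$ for $\xi<0$. Let $Z$ be the piece $\{\xi=0\}$ of the parallel. It is a single point if $d=3$.

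Put $F(\xi,\eta)=w_{ij}(Q)\cdot(\theta(t,\omega)-ae)$. Where the labels given by $P$ and $Q$ agree, $F$ has the sign of $\xi$. For fixed $\eta$, let $\ell(\eta)$ be the length of the set of $\xi$ where they disagree. If $\ell(\eta)<\ell'<b$, then $F(\cdot,\eta)$ takes both signs in $[-\ell',\ell']$. Since $F$ is bounded and Lipschitz, it follows in all cases that $|F(0,\eta)|\lesssim\ell(\eta)$. Integrating in $\eta$,
\begin{equation}\label{eqZ}
\int_Z|w_{ij}(Q)\cdot\theta|\,d\HH^{d-3}(\theta)\lesssim D+a\,|w_{ij}(Q)\cdot e|.
\end{equation}

\smallskip\noindent\emph{Step 2: walls determined by one parallel.}
Suppose that for $(P_0,t_0)$ the pieces $Z$ of one or two crossings of the wall $ij$ span $H$ linearly. Then $u\mapsto\int_Z|u\cdot\theta|$, summed over these pieces, is a norm on $w_{ij}(P)^\perp$, uniformly for $(P,t)$ near $(P_0,t_0)$. Since $w_{ij}(P)\cdot\theta=0$ on $Z$, and both normals are unit vectors, \eqref{eqZ} gives
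$$\min_\pm|w_{ij}(Q)\pm w_{ij}(P)|\lesssim D+a\,|w_{ij}(Q)\cdot e|.$$
If $w_{ij}(Q)$ is close to $-w_{ij}(P)$ and $a$ is small, then $F<0$ for $\xi>b/2$, and so $D\gtrsim1$. Thus the same bound holds for $|w_{ij}(Q)-w_{ij}(P)|$. Finally,
$$|w_{ij}(Q)\cdot e|\le\tau(P)+|w_{ij}(Q)-w_{ij}(P)|,$$
and the last term can be absorbed for small $a$. This proves \eqref{eqtrace} for this wall.

\smallskip\noindent\emph{Step 3: the case $d\ge4$.}
If $w_{ij}(P_0)\ne\pm e$, the wall $ij$ contains a crossing with $t_0\ne0$. Its piece $Z$ is an open subset of a sphere of dimension $d-3\ge1$, whose affine span is $H\cap\{z\cdot e=t_0\}$. Since $t_0\neq0$, $Z$ spans $H$ linearly, and Step 2 applies. For $k\ge3$ at most one edge of $P_0$ is parallel to $e$, and the remaining edges form a connected graph. For $k=2$ the only edge is not parallel to $e$, by assumption.

\smallskip\noindent\emph{Step 4: the case $d=3$.}
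Two distinct crossings of one wall at the same height $t_0\ne0$ are not antipodal, so they span $H$. For $k=2$ the wall meets $\bS$ in a great circle other than the equator, and such a pair exists.

Let $k=3$, and let $n$ be a unit vector in the spine of $P_0$. The walls meet $\bS$ in the half circles
$$\{\cos\psi\,n+\sin\psi\,b_l:\ 0<\psi<\pi\},\qquad b_l=-v_l/|v_l|,\quad l=1,2,3.$$
If $e\cdot b_l\ne0$, the height has a strict interior extremum on the $l$-th half circle, and this gives a pair of crossings as above. If $e\ne\pm n$, this happens for at least two walls, which suffices.

It remains to treat $e=n$. Take $t_0=1/\sqrt2$. The three walls have crossings $q_l=(e+b_l)/\sqrt2$. Let $w_l$ denote the normal to the $l$-th wall, and $q_l(P,t)$ the corresponding crossing for $(P,t)$ near $(P_0,t_0)$. Consider
$$\Psi:\PP\to\R^3,\qquad\Psi(Q)=\big(w_l(Q)\cdot q_l(P,t)\big)_{l=1}^3.$$
We have $\Psi(P)=0$, and $|\Psi(Q)|\lesssim D+a\,\tau(Q)$ by \eqref{eqZ}. For $(P,t)=(P_0,t_0)$, the differential of $\Psi$ at $P_0$ sends the infinitesimal rotation $\zeta\in\R^3$ to $(\zeta\cdot(w_l\times q_l))_l$. The vectors $w_l\times q_l=\pm(b_l-e)/\sqrt2$ are linearly independent. So $|P-Q|\lesssim D+a\,\tau(Q)$ for $Q$ in a fixed neighborhood of $P_0$, and \eqref{eqtrace} follows by absorption as before.

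For $Q$ outside this neighborhood we need $D\gtrsim1$. By \eqref{eqcont} and compactness, it is enough to show that $D_{t_0}(P_0,Q,0)=0$ implies $Q=P_0$. In that case $q_l$ lies in the closure of the $l$-th wall of $Q$. Thus $q_l=\cos\psi_l\,n'+\sin\psi_l\,b_l'$ with $\psi_l\in[0,\pi]$, where $n'$ and $b'_l$ correspond to $Q$. For $l\ne j$,
$$\cos\psi_l\cos\psi_j-\tfrac12\sin\psi_l\sin\psi_j=q_l\cdot q_j=\tfrac14.$$
So the three cosines are non-zero and have the same sign. Replacing $n'$ by $-n'$ if necessary, all $\psi_l$ lie in $[0,\pi/2)$. In this range the left hand side is strictly decreasing in each variable. Hence the three angles are equal, and then they equal $\pi/4$. Summing the $q_l$ gives $n'=e$. Therefore $b_l'=b_l$, that is, $Q=P_0$.
\end{proof}

\subsection{Two centers}

By translation and scaling we assume $x=0$ and $r=4$. Let $y=he$, with $|e|=1$ and $0<h\le h_0$, where $h_0$ is a small constant. For each $\rho>0$ choose, in a Borel way, $P_\rho\in\PP$ attaining $\ve(0,\rho)$ and $Q_\rho\in\PP$ attaining $\ve(y,\rho)$. The family $P_\rho$ is chosen independently of $y$. Define
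$$g(z)=P_{|z|}(z),\qquad g'(z)=Q_{|z-y|}(z-y).$$
If $z\in A_{g(z)}\cap A_{g'(z)}$, then $g(z)=g'(z)$, because the $A_i$ are disjoint. Hence
\begin{equation}\label{eqDelta}
\Delta:=\big|B(0,3)\cap\{g\ne g'\}\big|\lesssim\bar\ve(0,4)+\bar\ve(y,4).
\end{equation}
From now on we only use $g$ and $g'$. Put
$$M(\rho)=\sigma(\{\theta:g(\rho\theta)\ne g'(\rho\theta)\}),\qquad\text{so that}\qquad\int_{1/2}^{5/2}M(\rho)\,d\rho\lesssim\Delta.$$

For $z=\rho\,\theta(t,\omega)$, the number $|z-y|^2=\rho^2-2h\rho t+h^2$ does not depend on $\omega$. Write $Q_{\rho,t}=Q_{|z-y|}$ and $D(\rho,t)=D_t(P_\rho,Q_{\rho,t},h/\rho)$. Then
\begin{equation}\label{eqM}
M(\rho)=c_d\int_{-1}^1D(\rho,t)\,(1-t^2)^{(d-3)/2}\,dt.
\end{equation}
Let $\rho_1,\rho_2\in[\frac12,\frac52]$ with $|\rho_1-\rho_2|\le\kappa h$, and set
$$t^*=\frac{\rho_1}{\rho_2}\,t+\frac{\rho_2^2-\rho_1^2}{2h\rho_2}.$$
The parallel of height $t$ on $\partial B(0,\rho_1)$ and the parallel of height $t^*$ on $\partial B(0,\rho_2)$ lie on the same sphere centered at $y$. Thus, whenever $|t|,|t^*|<1$,
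\begin{equation}\label{eqstar}
Q_{\rho_2,t^*}=Q_{\rho_1,t},\qquad|t^*-t|\lesssim\kappa,\qquad\frac{dt^*}{dt}\approx1.
\end{equation}

\begin{lemma}\label{lemsoft}
For every $\eta>0$ there is $\kappa>0$ such that the following holds for $\rho_1,\rho_2\in[\frac12,\frac52]$. If $h\le\kappa$, $|\rho_1-\rho_2|\le\kappa h$ and $M(\rho_1)+M(\rho_2)\le\kappa$, then $|P_{\rho_1}-P_{\rho_2}|\le\eta$.
\end{lemma}

\begin{proof}
Fix a small $b>0$ and let $b\le|t|\le1-b$. Compare $P_{\rho_1}$ at height $t$, and $P_{\rho_2}$ at height $t^*$, with the same partition $Q_{\rho_1,t}$. By \eqref{eqstar}, and by \eqref{eqcont} on a compact set,
$$D_t(P_{\rho_1},P_{\rho_2},0)\le D(\rho_1,t)+D(\rho_2,t^*)+o(1),$$
where $o(1)\to0$ as $\kappa\to0$, uniformly for fixed $b$. Integrating in $t$ and using \eqref{eqM},
$$\sigma(\{P_{\rho_1}\ne P_{\rho_2}\})\lesssim b+C(b)\,\kappa+o(1).$$
This is as small as we wish if we choose first $b$ and then $\kappa$.
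\end{proof}

When $k=2$ we will use a small parameter $\eta_0$, fixed in Section \ref{secend} in terms of $d$ only.

\begin{lemma}\label{lemstep}
There is $\kappa>0$ such that the following holds if $h_0$ is small enough. Let $\rho_1,\rho_2\in[\frac12,\frac52]$ with $|\rho_1-\rho_2|\le\kappa h$. If $k=2$, assume also that $\tau(P_{\rho_1})\le1-\eta_0$. Then
\begin{equation}\label{eqstep}
|P_{\rho_1}-P_{\rho_2}|\lesssim M(\rho_1)+M(\rho_2)+h\,\tau(P_{\rho_1}).
\end{equation}
\end{lemma}

\begin{proof}
Cover $\PP$, or the compact set $\{\tau\le1-\eta_0\}$ if $k=2$, by finitely many neighborhoods $\UU$ from Lemma \ref{lemtrace}. We may assume $M(\rho_1)+M(\rho_2)\le\kappa$, since otherwise \eqref{eqstep} is trivial. For $\kappa$ small, Lemma \ref{lemsoft} shows that $P_{\rho_1}$ and $P_{\rho_2}$ belong to one and the same $\UU$.

Let $ij$ be an edge of the associated graph and let $t$ be in the middle half of $T_{ij}$. Then $t^*\in T_{ij}$ if $\kappa$ is small. We apply \eqref{eqtrace} twice, with the same $Q=Q_{\rho_1,t}$, and get
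$$|w_{ij}(P_{\rho_1})-w_{ij}(P_{\rho_2})|\lesssim D(\rho_1,t)+D(\rho_2,t^*)+h\,\tau(P_{\rho_1})+h\,\tau(P_{\rho_2}).$$
Now average in $t$ and use \eqref{eqM}. Since the graph is connected and $\sum_iv_i=0$, we obtain
$$|P_{\rho_1}-P_{\rho_2}|\lesssim M(\rho_1)+M(\rho_2)+h\,\tau(P_{\rho_1})+h\,\tau(P_{\rho_2}).$$
Finally $\tau(P_{\rho_2})\le\tau(P_{\rho_1})+2|P_{\rho_1}-P_{\rho_2}|$, and the last term is absorbed for small $h$.
\end{proof}

\subsection{Comparing volumes}

For $\rho\in[1,2]$, set
$$\osc(\rho)=\frac1{2h}\int_{\rho-h}^{\rho+h}|P_s-P_\rho|\,ds.$$

\begin{lemma}\label{lemvol}
There is $C_0=C_0(d)$ such that, if $h_0$ is small enough,
$$\tau(P_\rho)\le C_0\big(\Delta/h+\osc(\rho)\big)\qquad\text{for all }\rho\in[1,2].$$
\end{lemma}

\begin{proof}
By \eqref{eqmom}, both $\{g=i\}\cap B(0,\rho)$ and $\{g'=i\}\cap B(y,\rho)$ have measure exactly $|B(0,\rho)|/k$. Hence
$$\Big|\,|\{g=i\}\cap B(y,\rho)|-|\{g=i\}\cap B(0,\rho)|\,\Big|\le\Delta.$$
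The two balls differ only inside the shell $\rho-h\le|z|\le\rho+h$. By \eqref{eqPQ}, in this shell $g(z)=P_\rho(z)$ outside a set of measure $\lesssim h\osc(\rho)$. So the function $F_i(p)=|C_i(P_\rho)\cap B(p,\rho)|$ satisfies
$$|F_i(y)-F_i(0)|\lesssim\Delta+h\osc(\rho).$$

On the other hand,
$$\nabla F_i(p)=\rho^{d-1}\int_\bS\theta\,\chi_{C_i(P_\rho)}(p+\rho\theta)\,d\HH^{d-1}(\theta).$$
This is Lipschitz in $p$, because for $d\ge3$ a slab of width $t$ meets $\bS$ in measure $\lesssim t$. Also $F_i(y)=F_i(\Pi_{P_\rho}y)$, and $|\Pi_{P_\rho}y|\approx h\,\tau(P_\rho)$. By \eqref{eqmom} and Taylor's formula,
$$F_i(y)-F_i(0)=c_{d,k}\,\rho^{d-1}\,h\,v_i\cdot e+O\big(h^2\tau(P_\rho)^2\big).$$
Choose $i$ with $|v_i\cdot e|\ge\tau(P_\rho)/2$ and absorb the error term.
\end{proof}

\subsection{End of the proof}\label{secend}

Fix $\eta_0\in(0,1/8)$ with $2C_0\sqrt{\eta_0}\le1/4$, and then fix $\kappa$ as in Lemma \ref{lemstep}. We take $\kappa$ so small that Lemma \ref{lemsoft} also holds with $\eta=1/10$. We claim that, for $h_0$ small,
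\begin{equation}\label{eqtau}
\tau(P_\rho)\lesssim\gamma:=\Delta/h+M(\rho)\qquad\text{for all }\rho\in[1,2].
\end{equation}
Since $\tau\le1$, we may assume that $\gamma$ is smaller than any given constant.

Split $[\rho-h,\rho+h]$ into $\lceil4/\kappa\rceil$ equal intervals. In each of them choose a radius at which $M$ does not exceed its mean over that interval, which is $\lesssim\Delta/h$. Any $s\in[\rho-h,\rho+h]$ is joined to $\rho$ by a chain of boundedly many radii, with steps at most $\kappa h$, whose intermediate terms are among the chosen ones.

Suppose first that $k\ge3$. Applying \eqref{eqstep} along the chain, we get
$$|P_s-P_\rho|\lesssim M(s)+\gamma+h\,\tau(P_\rho).$$
Therefore $\osc(\rho)\lesssim\gamma+h\,\tau(P_\rho)$, and \eqref{eqtau} follows from Lemma \ref{lemvol} for small $h$. The same argument works if $k=2$ and $\tau(P_\rho)\le1-2\eta_0$. Indeed, the intermediate terms of the chain move by $\lesssim\gamma+h$, and so they stay in $\{\tau\le1-\eta_0\}$.

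Finally, we exclude the case $k=2$ and $\tau(P_\rho)>1-2\eta_0$. By symmetry, assume that $P_\rho$ belongs to $\mathcal N=\{P:w_{12}(P)\cdot e>1-2\eta_0\}$. This set has diameter at most $2\sqrt{\eta_0}$. Consider $s$ with $M(s)\le\kappa/2$ and a step of its chain. If one end has $\tau\le1-\eta_0$, then \eqref{eqstep} applies, and the step has length $\lesssim M(s)+\gamma+h$. Otherwise both ends have $\tau>1-\eta_0$, and by Lemma \ref{lemsoft} the sign of $w_{12}\cdot e$ is the same at both ends. By induction along the chain,
$$\dist(P_s,\mathcal N)\lesssim M(s)+\gamma+h.$$
This bound is trivial if $M(s)>\kappa/2$. So $\osc(\rho)\le2\sqrt{\eta_0}+C(\gamma+h)$. Then Lemma \ref{lemvol} gives $\frac34<\frac14+C(\gamma+h)$, which is false for small $\gamma$ and $h$. This proves \eqref{eqtau}.

To define the plane, consider the symmetric matrix
$$\mathcal A=\int_1^2\Pi_{P_\rho}\,d\rho,$$
which does not depend on $y$. By \eqref{eqtau},
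$$|\mathcal Ay|\lesssim h\int_1^2\tau(P_\rho)\,d\rho\lesssim\Delta+h\int_1^2M(\rho)\,d\rho\lesssim\Delta.$$
The eigenvalues $a_1\ge\dots\ge a_d$ of $\mathcal A$ lie in $[0,1]$ and add up to $k-1$. Hence $k-1\le(k-2)+(d-k+2)\,a_{k-1}$, and so $a_{k-1}\ge1/d$. Let $L$ be the span of the last $m=d-k+1$ vectors of a corresponding orthonormal eigenbasis. Then, for all $|y|\le h_0$,
$$\dist(y,L)\le d\,|\mathcal Ay|\lesssim\Delta.$$
Together with \eqref{eqDelta}, this proves Theorem \ref{teoA}.\qed

\section{Proof of Theorem \ref{teoB}}

By Theorem \ref{teoA} at radius $r/c$,
$$\beta_\mu(x,r)^2\lesssim\frac1{r^m}\int_{B(x,r)}\big(\bar\ve(x,r/c)^2+\bar\ve(y,r/c)^2\big)\,d\mu(y).$$
For $r\le R$, Fubini's theorem and the growth of $\mu$ give
$$\int_B\beta_\mu(x,r)^2\,d\mu(x)\lesssim C_\mu\int_{2B}\bar\ve(x,r/c)^2\,d\mu(x).$$
By Cauchy-Schwarz, $\bar\ve(x,r)^2\le r^{-d}\int_0^r\ve(x,\rho)^2\rho^{d-1}d\rho$. Hence, for every $t>0$,
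$$\int_0^t\bar\ve(x,r)^2\,\frac{dr}r\le\int_0^t\ve(x,\rho)^2\,\frac{d\rho}\rho.$$
This proves (a).

The set in (b) is Borel. By Theorem \ref{teoDF}, it suffices to show that each closed subset $F$ of it with $\HH^m(F)<\infty$ is $m$-rectifiable. The upper density of $\HH^m|_F$ is finite almost everywhere. So, up to a null set, $F$ is a countable union of Borel sets $F'$ such that $\int_0^1\ve(x,r)^2\,dr/r$ is bounded on $F'$, and $\mu=\HH^m|_{F'}$ satisfies $\mu(B(x,r))\le C_\mu r^m$ for all $x$ and $r$. By (a), $\int_0^1\beta_\mu(x,r)^2\,dr/r<\infty$ for $\mu$-a.e.\ $x$. The upper density of $\mu$ is positive and finite $\mu$-a.e., so $F'$ is $m$-rectifiable by Theorem \ref{teoAT}.\qed

\section{Proof of Theorem \ref{teoC}}

In this section $k=3$ and $B$ is the unit ball. We write $z=(s\cos\vp,s\sin\vp,\zeta)$, with $s\ge0$, $0\le\vp<2\pi$ and $\zeta\in\R^{d-2}$. The standard $Y$-partition is
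$$C_i=\Big\{\tfrac{2\pi(i-1)}3<\vp<\tfrac{2\pi i}3\Big\},\qquad L_i=C_i\cap\bS,\qquad B_i=C_i\cap B.$$
Put
$$\widetilde U=c\,s^{3/2}\sin(3\vp/2),\qquad U=|\widetilde U|,\qquad U_i=U\chi_{C_i},$$
with $c>0$ chosen so that $\|U_i\|_{L^2(\bS)}=1$. Then $U$ is harmonic in each $C_i$, and $U_i|_\bS$ is the first eigenfunction of $L_i$.

\subsection{The linearized problem}

Call a function $W$ \emph{antiperiodic} if it belongs to $H^1$ of the ball slit along $\{\vp=0\}$, and its traces on the two sides of the slit are opposite. Set
$$\QQ(W)=\int_B|\nabla W|^2-\frac32\int_\bS W^2.$$
By a rotation field we mean an operator $X=\Xi z\cdot\nabla$, with $\Xi$ an antisymmetric matrix.

\begin{lemma}\label{lemlin}
Let $W$ be antiperiodic. Suppose that, in $L^2(\bS)$, $W$ is orthogonal to $U_1,U_2,U_3$ and to $X\widetilde U$ for every rotation field $X$. Then $\QQ(W)\ge\frac14\|W\|_{L^2(\bS)}^2$.
\end{lemma}

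\begin{proof}
We first describe the spectrum of the spherical Laplacian with antiperiodic conditions. Consider the functions
$$F=s^\ell e^{\pm i\ell\vp}\,p(\zeta),\qquad\ell\in\{\tfrac12,\tfrac32,\dots\},$$
with $p$ a homogeneous polynomial of degree $j$. They span a dense subspace of $L^2(\bS)$. They belong to the domain of the operator, because they have finite energy and $\{s=0\}$ has zero capacity. With $\gamma=\ell+j$, we have on $\bS$
$$-\Delta_\bS F=\gamma(\gamma+d-2)\,F-s^\ell e^{\pm i\ell\vp}\,\Delta p.$$
So the operator is triangular, and its eigenvalues are $\gamma(\gamma+d-2)$ with $\gamma\in\{\frac12,\frac32,\frac52,\dots\}$.

The eigenspace for $\gamma=\frac12$ consists of the multiples of the functions $s^{1/2}\cos\frac{\vp-\vp_0}2$. The eigenspace for $\gamma=\frac32$ is spanned by the real and imaginary parts of $s^{3/2}e^{3i\vp/2}$ and $\zeta_j\,s^{1/2}e^{i\vp/2}$. That is, it is spanned by $\widetilde U=U_1-U_2+U_3$ and the functions $X\widetilde U$.

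Let $W_\gamma$ be the components of $W|_\bS$ in these eigenspaces. Then $W_{3/2}=0$. In each mode, the homogeneous extension of degree $\gamma$ has the least energy. Hence
\begin{equation}\label{eqQ}
\QQ(W)\ge\sum_\gamma\big(\gamma-\tfrac32\big)\|W_\gamma\|^2\ge\|W\|^2-2\|W_{1/2}\|^2,
\end{equation}
with norms in $L^2(\bS)$.

Let $\psi$ be a unit multiple of $s^{1/2}\cos\frac{\vp-\vp_0}2$ with $\langle W,\psi\rangle=\|W_{1/2}\|$, and put $p_0=\sum_i\langle\psi,U_i\rangle^2$. Since $W$ is orthogonal to the orthonormal functions $U_i$,
\begin{equation}\label{eqp}
\|W_{1/2}\|^2\le(1-p_0)\,\|W\|^2.
\end{equation}
To compute $p_0$, let $\vp_i=(2i-1)\pi/3$. Then
$$\int_{|\vp-\vp_i|<\pi/3}\cos\frac{3(\vp-\vp_i)}2\,\cos\frac{\vp-\vp_0}2\,d\vp=\frac{3\sqrt3}4\cos\frac{\vp_i-\vp_0}2,\qquad\sum_i\cos^2\frac{\vp_i-\vp_0}2=\frac32.$$
The angular factors of $U_i$ and $\psi$ have squared norms $\pi/3$ and $\pi$. Therefore
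$$p_0=\frac{243}{32\pi^2}\,K,\qquad K=\frac{\big(\int s^2\,d\sigma\big)^2}{\int s\,d\sigma\,\int s^3\,d\sigma}.$$
Let $G$ be a standard Gaussian vector in $\R^d$ and $R=|(G_1,G_2)|$. Then $\mathbb ER^a=\mathbb E|G|^a\int s^a\,d\sigma$. By Cauchy-Schwarz,
$$K=\frac{(\mathbb ER^2)^2}{\mathbb ER\;\mathbb ER^3}\cdot\frac{\mathbb E|G|\;\mathbb E|G|^3}{(\mathbb E|G|^2)^2}\ge\frac{(\mathbb ER^2)^2}{\mathbb ER\;\mathbb ER^3}=\frac8{3\pi}.$$
Thus $p_0\ge81/(4\pi^3)>5/8$. By \eqref{eqQ} and \eqref{eqp}, $\QQ(W)\ge(2p_0-1)\|W\|^2\ge\frac14\|W\|^2$.
\end{proof}

\subsection{An identity for the deficit}

Let $\Omega_1,\Omega_2,\Omega_3\subset\bS$ be disjoint, open and non-empty, and let $\DD=\sum_i\alpha_i-\frac92$. Choose $P\in\PP$ maximizing $\sum_i\langle u_i,U_i^P\rangle$. After an orthogonal transformation, $P$ is the standard partition. The functions $f_i(z)=|z|^{\alpha_i}u_i(z/|z|)$ have disjoint positivity sets, and $\int_B|\nabla f_i|^2=\alpha_i$. Define
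$$V_i=f_i-\sum_{j\ne i}f_j-U\quad\text{in }B_i,$$
and
$$n_0^2=\sum_i\int_{L_i}V_i^2,\qquad N^2=n_0^2+\sum_i\int_{B_i}|\nabla V_i|^2.$$
The quantity $N$ is comparable to $\sum_i\|V_i\|_{H^1(B_i)}$. Notice that
\begin{equation}\label{equV}
u_i=(U+V_i)_+\ \text{ on }L_i,\qquad u_i\le(U+V_j)_-\le|V_j|\ \text{ on }L_j,\quad j\ne i.
\end{equation}

Let $\QQ_i$ be the form $\QQ$ with the integrals restricted to $B_i$ and $L_i$. Since the $f_j$ have disjoint positivity sets, $\DD=\sum_i\QQ_i(U+V_i)$. Integrating by parts, we find that $\QQ_i(U)=0$ and
$$\QQ_i(U,V_i)=-\int_{B\cap\partial C_i}|\nabla U|\,V_i.$$
Let $\Gamma_{ij}$ be the part of the wall $ij$ inside $B$. There $|\nabla U|$ is the same from both sides, and $V_i+V_j=-2f_l\le0$, where $l$ is the third index. We conclude that
\begin{equation}\label{eqid}
\DD=N^2-\frac52\,n_0^2+2\sum_{i<j}\int_{\Gamma_{ij}}|\nabla U|\,|V_i+V_j|.
\end{equation}
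The last term penalizes, to first order, the presence of the third phase on a wall. This is what will make the limit problem linear.

\begin{lemma}\label{lemasym}
We have $\sigma(\Omega_i\triangle L_i)+\|u_i-U_i\|_{L^2(\bS)}\lesssim N$ for each $i$.
\end{lemma}

\begin{proof}
The $L^2$ bound follows from \eqref{equV}. Up to a null set, $\Omega_i\setminus L_i\subset\bigcup_{j\ne i}(L_j\setminus\Omega_j)$. So it is enough to estimate $\sigma(L_i\setminus\Omega_i)$.

On the cone over $L_i\setminus\Omega_i$ we have $f_i=0$ a.e., and so $|V_i|\ge U$. Let $G=\chi V_i$, where $\chi\in C_c^\infty(B)$ equals $1$ on $\frac12B$. Then
$$\sigma(L_i\setminus\Omega_i)\lesssim|\{z\in C_i:U\le|G|\}|.$$
Consider the arc $I\subset C_i$ on which $s$ and $\zeta$ are fixed. Since $U=c\,s^{3/2}|\sin(3\vp/2)|$, the part of $I$ where $U\le|G|$ has length
$$\lesssim s^{-1/2}\sup_I|G|\lesssim s^{-1/2}\int_I\big(s^{-1}|G|+|\nabla G|\big)\,d\HH^1.$$
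Integrate in $s$ and $\zeta$, and use the inequality $\int_0^\infty s^{-1/2}|G|\,ds\le2\int_0^\infty s^{1/2}|\partial_sG|\,ds$. We get
$$\sigma(L_i\setminus\Omega_i)\lesssim\int_{B_i}\big(s^{-3/2}|G|+s^{-1/2}|\nabla G|\big)\lesssim\int_{B_i}s^{-1/2}|\nabla G|\lesssim N,$$
because $s^{-1/2}\in L^2(B)$.
\end{proof}

\subsection{Proof of (a)}

Suppose that (a) fails. Then there is a sequence of triples with $\ve(\Omega)\to0$ that violate \eqref{eqC} with constants $c\to0$. We omit the index of the sequence and pass to subsequences freely. The minimum in \eqref{eqC} is bounded, so $\limsup\DD\le0$. By Lemma \ref{lemasym} and \eqref{eqid}, we have $N>0$ and
\begin{equation}\label{eqcontra}
\limsup\DD/N^2\le0.
\end{equation}

We first show that $n_0\to0$. Use for a moment coordinates in which the standard partition attains $\ve(\Omega)$. The $u_i$ are bounded in $H^1(\bS)$, so they converge weakly in $H^1$ and strongly in $L^2$. The limit of $u_i$ vanishes a.e.\ outside $L_i$, and hence belongs to $H^1_0(L_i)$. Thus $\liminf\alpha_i\ge3/2$ for each $i$. Since $\limsup\DD\le0$, it follows that $\alpha_i\to3/2$ and that the limit of $u_i$ is $U_i$. So $\|u_i-U_i^P\|_{L^2(\bS)}\to0$ also for the maximizing $P$, and therefore $n_0\to0$.

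The functions $V_i/N$ converge weakly in $H^1(B_i)$ to some $W_i$, and their traces converge in $L^2$. By \eqref{eqid} and \eqref{eqcontra},
$$\int_{\Gamma_{ij}}|\nabla U|\,\frac{|V_i+V_j|}N\lesssim N\qquad\text{and}\qquad N\lesssim n_0\to0.$$
Hence $W_i=-W_j$ on $\Gamma_{ij}$. This means that the function $W$ equal to $(-1)^{i-1}W_i$ in $B_i$ is antiperiodic. Also, $\sum_i\QQ_i(V_i)=N^2-\frac52n_0^2\le\DD$. By lower semicontinuity, $\QQ(W)\le0$.

Next we check the orthogonality conditions of Lemma \ref{lemlin}. We have
$$|(U+V_i)_+^2-U^2-2UV_i|\le V_i^2.$$
Together with \eqref{equV} and $\|u_i\|_{L^2(\bS)}=\|U_i\|_{L^2(\bS)}$, this gives $|\int_{L_i}UV_i|\le N^2$. So $W$ is orthogonal to each $U_i$.

Let $X$ be a rotation field. By the choice of $P$, $\sum_i\int_{L_i}u_i\,XU=0$. Moreover $\int_{L_i}U\,XU=0$, and $u_i=U+V_i+(U+V_i)_-$ on $L_i$. Since $XU$ is bounded,
$$\Big|\sum_i\int_{L_i}V_i\,XU\Big|\lesssim\sum_i\int_{L_i\cap\{|V_i|\ge U\}}|V_i|=o(N).$$
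In the last step we used Cauchy-Schwarz and the fact that $\sigma(L_i\cap\{|V_i|\ge U\})\to0$, because $n_0\to0$. So $W$ is orthogonal to $X\widetilde U$.

By Lemma \ref{lemlin}, $W=0$ on $\bS$. That is, $n_0/N\to0$. But then \eqref{eqid} gives $\liminf\DD/N^2\ge1$, which contradicts \eqref{eqcontra}.\qed

\subsection{Proof of (b)}

If $\ve(\Omega)\le\ve_0$, then (b) follows from (a). For the remaining triples we need the uniqueness of the $Y$-partition for the min-max problem (compare \cite{HHT,OV1}) in the class of Sobolev functions. We deduce it from the facts in Section \ref{sectri}.

\begin{lemma}\label{lemminmax}
Let $u_1,u_2,u_3\in H^1(\bS)$ be non-negative, with $u_iu_j=0$ for $i\ne j$. Suppose that $\|u_i\|_{L^2(\bS)}=1$ and $\int_\bS|\nabla u_i|^2\le\frac32(d-\frac12)$ for each $i$. Then there is $P\in\PP$ with $u_i=U_i^P$ for all $i$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{t\in[0,1]^3:t_1+t_2+t_3=1\}$. For $t\in\Sigma$, let $h^t$ be the minimizer with trace $(t_iu_i)_i$. Comparison with the $\frac32$-homogeneous extension gives $N_{h^t}(1)\le3/2$. If $N_{h^t}(0^+)\ge3/2$ for some $t$, then $h^t$ is $\frac32$-homogeneous by (H2), and the lemma follows from (H4).

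Suppose instead that $N_{h^t}(0^+)<3/2$ for all $t$. Let $O_i$ be the relatively open set of those $t_0\in\Sigma$ such that $h_i^t$ vanishes in a fixed neighborhood of $0$ for all $t$ near $t_0$. By (H1) and (H3), the $O_i$ cover $\Sigma$, and $O_i$ contains the side $\{t_i=0\}$. By (H2), no point belongs to all three $O_i$. Thus the closed sets $\Sigma\setminus O_i$ cover $\Sigma$, and the $i$-th one misses the side $\{t_i=0\}$. By the Knaster-Kuratowski-Mazurkiewicz lemma they have a common point. This is impossible, since the $O_i$ cover $\Sigma$.
\end{proof}

If (b) failed, there would be triples with $\ve(\Omega)>\ve_0$ and $\limsup\max_i\alpha_i\le3/2$. Along a subsequence, the eigenfunctions would converge in $L^2$ to a triple as in Lemma \ref{lemminmax}, and hence to some $(U_i^P)_i$. Since $u_i=0$ a.e.\ outside $\Omega_i$ and $U_i^P>0$ on $L_i(P)$, this forces $\sigma(L_i(P)\setminus\Omega_i)\to0$. This is a contradiction.\qed

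\section{Proof of Theorem \ref{teoD} and Corollary \ref{coroACF}}

Apply Theorem \ref{teoC} on each sphere. If $\ve(x,r)\le\ve_0$, part (a) gives
\begin{equation}\label{eqloc}
\ve(x,r)^2\lesssim\sum_i\alpha_i(x,r)-\frac92.
\end{equation}
If $\ve(x,r)>\ve_0$, part (b) gives $\delta(x,r)\gtrsim1$. Thus $\ve(x,r)^2\lesssim\delta(x,r)$ for all $x$ and $r$. Both sets in Theorem \ref{teoD} are therefore contained in the set of Theorem \ref{teoB}(b) with $k=3$, which is $(d-2)$-rectifiable.

For the corollary, let $\ve(x,r)\to0$. Then $x$ is in the closure of each $\Omega_i$, so all the $u_i$ vanish at $x$. Let $I_i(r)$ be the $i$-th integral in the definition of $J(x,r)$. The computation of Alt, Caffarelli and Friedman \cite{ACF} treats each phase separately. It shows that $I_i$ is finite and absolutely continuous, and that $rI_i'(r)\ge2\alpha_i(x,r)\,I_i(r)$ for a.e.\ $r$. By \eqref{eqloc}, for a.e.\ small $r$ with $J(x,r)>0$,
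$$\frac{\partial_rJ(x,r)}{J(x,r)}\ge\frac2r\Big(\sum_i\alpha_i(x,r)-\frac92\Big)\gtrsim\frac{\ve(x,r)^2}r.$$
So $J(x,\cdot)$ is non-decreasing near $0$. If $J(x,0^+)>0$, we integrate this inequality, as in the two-phase argument of \cite{FTV1}, and get $\int_0^1\ve(x,r)^2\,dr/r<\infty$. Theorem \ref{teoB}(b) completes the proof.\qed

\section{Two examples}\label{secex}

We use the coordinates $(s,\vp,\zeta)$ of the previous sections. Given a smooth function $\vartheta:(0,\infty)\to\R$, let $\Omega_i$ be the set where $\vp-\vartheta(s)$ belongs to $(\frac{2\pi(i-1)}3,\frac{2\pi i}3)$ modulo $2\pi$. The junction is the $(d-2)$-plane $\{s=0\}$. Let $x$ be any point on it, let $r$ be small, and put $T=\log(1/r)$.

First take $\vartheta(s)=\log\log(1/s)$ for small $s$. For $0<s\le1$ we have $|\vartheta(rs)-\vartheta(r)|\le T^{-1}\log(1/s)$. Comparing with the $Y$-partition rotated by $\vartheta(r)$,
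$$\ve(x,r)\lesssim\int_\bS|\vartheta(rs)-\vartheta(r)|\,d\sigma\lesssim\frac1T.$$
So $\int_0^1\ve(x,r)^2\,dr/r<\infty$. However, $\vartheta(r)\to\infty$, and every rotation of the $Y$-partition about its spine is a blow-up at $x$. Thus there is no tangent cone at any point of the junction.

Next take $\vartheta(s)=\sin(\log(1/s))/\sqrt{\log(1/s)}$ for small $s$. Now $\vartheta(s)\to0$, so the standard $Y$-partition $P_0$ is tangent at every point of the junction. The trace of the sets on $\partial B(x,r)$ is within $CT^{-1/2}$ of $P_0$ in measure, so a minimizing $P$ satisfies $|P-P_0|\lesssim T^{-1/2}$. Consider the circles of $\bS$ on which $s\ge\frac12$ and $\zeta$ are fixed. On each of them, the three walls of $P$ are displaced from those of $P_0$ by three angles. Their mean is $a+O(1/T)$, with $a$ independent of the circle, because the first order contributions of a tilt of the spine cancel. Hence
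$$\ve(x,r)\ge c\,\inf_a\int_{\{s\ge1/2\}}|\vartheta(rs)-a|\,d\sigma-\frac CT\gtrsim T^{-1/2}$$
for all small $r$. So $\int_0^1\ve(x,r)^2\,dr/r=\infty$ at every point of the junction.

\end{document}
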